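\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\title{Bi-Lipschitz realization of homeomorphisms with finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a homeomorphism with finite topological entropy of a compact metrizable space $X$ of dimension $n<\infty$. We prove that $X$ can be embedded into $\R^{2n+1}$ in such a way that $T$ becomes bi-Lipschitz. Consequently, a homeomorphism is conjugate to the restriction of a bi-Lipschitz map of a Euclidean space to a compact invariant set if and only if its dimension and its entropy are finite. This is a converse to Kushnirenko's theorem. The dimension $2n+1$ is optimal, ``Lipschitz'' cannot be improved to ``$C^1$'', and the statement is false for noninvertible maps.
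\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $X$ is a nonempty compact metrizable space and $\dim X$ is its covering dimension. Logarithms are in base $2$, and $h(T)$ denotes the topological entropy of a continuous map $T:X\to X$. We say that $T$ is \emph{realized} by a map $\Phi:\R^N\to\R^N$ if there is a topological embedding $f:X\to \R^N$ with $\Phi\circ f=f\circ T$. A bijection of a metric space is $L$-bi-Lipschitz if both it and its inverse are $L$-Lipschitz.

A subset of a metric space is $r$-separated if its distinct points are at distance at least $r$. For $K\ge1$ and $s>0$, a metric space is \emph{$(K,s)$-homogeneous} if, whenever $0<r\le R$, every $r$-separated set of diameter at most $R$ has at most $K(R/r)^s$ points. The infimum of those $s$ for which this holds with some $K$ is the Assouad dimension of the space. The space is \emph{doubling} if its Assouad dimension is finite.

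The realization problem of dynamics asks which abstract systems occur inside regular maps of finite dimensional spaces. If regular means continuous, then the answer is given by the Menger--N\"obeling theorem: a space of dimension $n$ embeds into $\R^{2n+1}$, and every continuous self-map of its image extends to $\R^{2n+1}$. As soon as the map is required to be Lipschitz, a dynamical obstruction appears. It was found by Kushnirenko~\cite{Kus65}; for the following version see~\cite[Thm.~3.2.9]{KH95}.

\begin{theorem}[Kushnirenko's theorem]\label{thm:kush}
Let $Y$ be a compact subset of an $N$-dimensional normed space, and let $S:Y\to Y$ be $L$-Lipschitz for some $L\ge 1$. Then $h(S)\le N\log L$.
\end{theorem}

Thus a system that is realized by a Lipschitz map has finite dimension and finite entropy, and one would like to know whether there is any further obstruction. The difficulty is that these two conditions are asymptotic, while the conclusion is uniform. Finite entropy bounds the number of orbit segments at a given resolution only after a waiting time, and this time may grow arbitrarily fast as the resolution improves. For a Lipschitz map of $\R^N$, on the other hand, orbits branch by a bounded amount at every step, at every resolution and at every point. To the best of our knowledge, a converse to Theorem~\ref{thm:kush} was available only for special classes of systems; see Section~\ref{sec:previous}.

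Our main result is that for homeomorphisms there is no further obstruction, and that the dynamics costs no additional dimensions. Nothing is assumed about the periodic points.

\begin{theorem}\label{thm:main}
Let $T:X\to X$ be a homeomorphism with $\dim X=n<\infty$ and $h(T)<\infty$. Then there exist a topological embedding $f:X\to \R^{2n+1}$ and $L\in[1,\infty)$ such that
$$
\frac1L\|f(x)-f(y)\|_2\le \|f(Tx)-f(Ty)\|_2\le L\|f(x)-f(y)\|_2\qquad\forall\, x,y\in X.
$$
\end{theorem}

The proof gives
\begin{equation}\label{eq:L bound}
\log L\le \kappa_n\big(1+h(T)\big),
\end{equation}
where $\kappa_n$ depends only on $n$. By Theorem~\ref{thm:kush}, the linear dependence on $h(T)$ cannot be improved. The dimension $2n+1$ is needed even when $T$ is the identity, by the van Kampen--Flores theorem~\cite[Sec.~5.1]{Mat03}.

\begin{corollary}\label{cor:char}
The following conditions on a homeomorphism $T:X\to X$ are equivalent.
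\begin{enumerate}
\item[(i)] $\dim X<\infty$ and $h(T)<\infty$.
\item[(ii)] $T$ is realized by a Lipschitz map of some $\R^N$.
\item[(iii)] $T$ is realized by a volume preserving bi-Lipschitz homeomorphism of some $\R^N$.
\end{enumerate}
One can take $N=2\dim X+1$ in {\rm (ii)} and $N=4\dim X+2$ in {\rm (iii)}.
\end{corollary}

\subsection{Doubling metrics, and the limits of Theorem~\ref{thm:main}}
The heart of the matter is the following intrinsic statement.

\begin{theorem}\label{thm:metric}
Let $T:X\to X$ be a homeomorphism with $\dim X=n<\infty$ and $h(T)<\infty$. For every $s>n$ there exist $\mu\in\N$ and a metric $d$ that induces the topology of $X$, such that $(X,d)$ is $(\mu^{2s},s)$-homogeneous and $T$ is $\mu^2$-bi-Lipschitz on $(X,d)$. Moreover, $\log\mu$ is at most $1+h(T)$ times a constant that depends only on $n$ and $s$.
\end{theorem}

Assouad dimension is never smaller than covering dimension. So, if $h(T)<\infty$, the infimum of the Assouad dimensions of the compatible metrics that make $T$ bi-Lipschitz is exactly $\dim X$.

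If $T$ is bi-Lipschitz for $d$, then it is also bi-Lipschitz for the snowflake $d^\alpha$, for every $\alpha\in(0,1)$. Hence Theorem~\ref{thm:metric} and Assouad's embedding theorem~\cite{Ass83} already give Theorem~\ref{thm:main} with some finite dimension in place of $2n+1$. To reach $2n+1$ we use the following auxiliary form of Assouad's theorem, which is proved in Section~\ref{sec:random}.

\begin{proposition}\label{prop:assouad}
Fix $s>0$ and an integer $N>2s$. There exist $\alpha\in(0,1)$ and $\kappa>0$, depending only on $N$ and $s$, such that for every compact $(K,s)$-homogeneous metric space $(X,d)$, the space $(X,d^\alpha)$ has a bi-Lipschitz embedding into $\R^N$ with distortion at most $(2K)^\kappa$.
\end{proposition}

In Section~\ref{sec:examples} we show that two natural strengthenings of Theorem~\ref{thm:main} are false, even if the target dimension is unrestricted.

\begin{theorem}\label{thm:examples}
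\leavevmode
\begin{enumerate}
\item[(a)] There is a continuous map with zero entropy, on a one-dimensional compact metrizable space, that is not realized by a Lipschitz map of any $\R^N$.
\item[(b)] There is a homeomorphism with finite entropy, on a zero-dimensional compact metrizable space, that is not realized by a $C^1$ map of any $\R^N$.
\end{enumerate}
\end{theorem}

We do not know the best dimension in part (iii) of Corollary~\ref{cor:char}.

\begin{question}
Is every homeomorphism with finite entropy of an $n$-dimensional compact metrizable space realized by a bi-Lipschitz homeomorphism of $\R^{2n+2}$?
\end{question}

\subsection{Earlier work and an outline of the proof of Theorem~\ref{thm:main}}\label{sec:previous}
When $T$ is the identity, the existence of compatible metrics whose Assouad dimension is $\dim X$ is a theorem of Luukkainen~\cite{Luu98}. For expansive homeomorphisms, Fathi~\cite{Fat89} constructed a metric of finite box dimension in which $T$ is bi-Lipschitz, and for mixing Smale spaces Gerontogiannis~\cite{Ger22} obtained Ahlfors regular metrics of this kind. Dai, Zhou and Geng~\cite{DZG98} proved a version of Theorem~\ref{thm:kush} for Hausdorff dimension. Roth and Roth~\cite{RR20} took up the problem of reversing that inequality by a choice of metric, and did so for linear maps of tori and for positively expansive maps. Boro\'nski, Kupka and Oprocha~\cite{BKO19} embedded every minimal Cantor system into $\R$ with vanishing derivative; this is a pointwise condition, which does not restrict the entropy. In infinite dimensions, the analogous problem of finding a metric that realizes the mean dimension was studied by Lindenstrauss~\cite{Lin99} and by Lindenstrauss and Tsukamoto~\cite{LT19}, under aperiodicity assumptions.

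We obtain the metric of Theorem~\ref{thm:metric} from a sequence of neighborhoods of the diagonal of $X\times X$, by a variant of Frink's chain construction~\cite{Fri37}. The sequence is built in stages, and each stage supplies finitely many consecutive scales. Within a stage, a point is described by $n+1$ symbolic names of its orbit and by a vector of weights in an $n$-simplex. The weights interpolate between the names, and they are almost invariant under $T$. They are obtained by splitting $X$ into zero-dimensional sets and averaging along orbits, in the spirit of the long and thin covers of~\cite{BLR08,KR17}. The weights account for the exponent $n$, while the names contribute only a constant factor per scale.

Since the weights are not exactly invariant, they eventually have to be replaced by new ones. At that moment the old geometry is recorded by a coloring with a bounded number of colors. If this were repeated naively, the number of colors would grow at each stage. We prevent this by running a second name alongside each name that records colors. The second name branches at a rate that depends only on $h(T)$, and it is revealed twice as fast. After a long wait it therefore determines the first one, and the constants return to their original values. The second name uses markers as in Krieger's embedding theorem~\cite{Kri82}. We allow markers with the same label to be close to each other, and for this reason periodic points need no separate treatment.

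In the proof of Proposition~\ref{prop:assouad} we sum random maps over widely separated scales, and we use the Lov\'asz Local Lemma to separate pairs of net points. This technique is due to Gupta, Krauthgamer and Lee~\cite{GKL03}, Abraham, Bartal and Neiman~\cite{ABN08}, and Naor and Neiman~\cite{NN12}. To get the threshold $N>2s$ we also keep track of how many net points are still unseparated after each scale. This is done by a moment estimate of the type used in the theory of local nondeterminism~\cite{Ber73}.

\section{Preliminaries}\label{sec:prelim}

In this section and the next, $T:X\to X$ is a homeomorphism, $n=\dim X<\infty$, and $h(T)<\infty$. A set $Z\subseteq X$ is invariant if $TZ=Z$.

We use three classical facts about a separable metrizable space $Y$; see~\cite[Ch.~1]{Eng78}. First, $\dim Y\le k$ if and only if $Y$ has a countable base whose members have boundaries of dimension at most $k-1$, where $\dim\emptyset=-1$. Second, a countable union of closed subsets of $Y$ of dimension at most $k$ has dimension at most $k$. Third, if $Z\subseteq Y$ has dimension at most $0$, then for every closed set $A$ and open set $V\supseteq A$ there is an open set $G$ with $A\subseteq G\subseteq V$ and $\partial G\cap Z=\emptyset$.

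\begin{lemma}\label{lem:decomposition}
There are invariant sets $Z_0,\ldots,Z_n$ of dimension at most $0$ whose union is $X$.
\end{lemma}

\begin{proof}
Let $Y\subseteq X$ be invariant with $\dim Y\le k$. Choose a countable base of $Y$ whose members have boundaries (in $Y$) of dimension at most $k-1$. Let $Y'$ be the union of the images of these boundaries under all the powers of $T$. Then $Y'$ is invariant and $\dim Y'\le k-1$. The set $Y\smallsetminus Y'$ is invariant, and it has a base of relatively clopen sets. Starting from $Y=X$ and repeating this $n+1$ times proves the lemma.
\end{proof}

A \emph{filtration with branching $b$} is a sequence $\pi=(\pi_i)_{i\ge 0}$ of functions on $X$, not necessarily continuous, with the following two properties.
\begin{itemize}
\item If $\pi_{i+1}(x)=\pi_{i+1}(y)$, then $\pi_i(T^lx)=\pi_i(T^ly)$ for $l\in\{-1,0,1\}$.
\item $\pi_0$ takes at most $b$ values, and $\pi_{i+1}$ takes at most $b$ values on each level set of $\pi_i$.
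\end{itemize}
A function on $X$ is \emph{regular on $Z$} if each point of $Z$ has a neighborhood in $X$ on which it is constant. A filtration is regular on $Z$ if all of its terms are. Set
\begin{equation}\label{eq:def b}
\beta\eqdef\lfloor 2h(T)\rfloor+1\qquad\mathrm{and}\qquad b\eqdef 16^{\beta+1}.
\end{equation}
The next lemma is the only place where the entropy is used. Its point is that $b$ does not depend on the cover.

\begin{lemma}\label{lem:names}
For every open cover $\mathscr U=\{U_1,\ldots,U_a\}$ of $X$ there is $W\in\N$ with the following property. If $Z\subseteq X$ is invariant and $\dim Z\le 0$, then there are a filtration $P$ with branching $a^2$ and a filtration $Q$ with branching $b$, both regular on $Z$, such that:
\begin{enumerate}
\item[(i)] each level set of $P_0$ is contained in a member of $\mathscr U$;
\item[(ii)] for every $i\ge W$, the function $P_{2i-2W}$ is constant on each level set of $Q_i$.
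\end{enumerate}
\end{lemma}

\begin{proof}
Since $\beta>2h(T)$, for large $W$ the cover $\bigvee_{|l|\le W}T^{-l}\mathscr U$ has a subcover with at most $2^{\beta W}$ members. Fix such a $W$. Write the subcover, with repetitions if necessary, as $\{V_\xi\}$, where $\xi$ ranges over the words of length $W$ in an alphabet of $2^\beta$ letters. For $|l|\le W$ choose an index $\iota(\xi,l)$ with $T^lV_\xi\subseteq U_{\iota(\xi,l)}$.

Shrink $\{V_\xi\}$ to a closed cover and apply the third fact above. This gives open sets $G_\xi\subseteq V_\xi$ that cover $X$ and whose boundaries miss $Z$. Order the words linearly, and let $\xi(x)$ be the least word $\xi$ with $x\in G_\xi$. The function $x\mapsto\xi(x)$ is regular on $Z$.

By recursion on $\xi(x)$, declare $x$ to be \emph{marked} if there is no marked point $T^lx$ with $|l|\le W$ and $\xi(T^lx)<\xi(x)$. It is immediate that
\begin{gather}
\text{for every $x$ there is $|l|\le W$ such that $T^lx$ is marked,}\label{eq:dense marks}\\
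\text{if $x$ and $T^lx$ are marked and $|l|\le W$, then $\xi(x)=\xi(T^lx)$.}\label{eq:equal marks}
\end{gather}
Whether $x$ is marked depends only on the words $\xi(T^lx)$ with $|l|\le W2^{\beta W}$. Each function defined below therefore depends on finitely many of the words $\xi(T^lx)$. Since $Z$ is invariant, all these functions are regular on $Z$.

Let $\chi(x)=\iota(\xi(T^lx),-l)$, where $l$ is the least integer as in~\eqref{eq:dense marks}. Then $x\in U_{\chi(x)}$. Hence
$$
P_i(x)\eqdef\big(\chi(T^lx)\big)_{|l|\le i}
$$
is a filtration with branching $a^2$ that satisfies (i).

Let $Q'_i(x)$ be the following record: for each $|l|<i$, whether $T^lx$ is marked, and if it is, the first $\min\{i-|l|,W\}$ letters of $\xi(T^lx)$. Then $Q'_0$ is constant, and $Q'_{i+1}(x)$ determines $Q'_i(T^lx)$ for $|l|\le 1$. In addition to $Q'_i(x)$, the record $Q'_{i+1}(x)$ says whether the points $T^{\pm i}x$ are marked, and it gives letter number $i+1-|l|$ of $\xi(T^lx)$ for each marked $T^lx$ with $i-W<|l|\le i$. By~\eqref{eq:equal marks}, those among the latter points that have $l\ge0$ all carry the same word. If $l_0$ is the least such $l$, then the first $i-l_0$ letters of this word already appear in $Q_i'(x)$, so only one letter is new. The same holds for $l<0$. Thus $Q'$ is a filtration with branching $4\cdot 2^{2\beta}$, and $Q_i\eqdef Q'_{2i}$ is a filtration with branching $b$.

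Finally, $Q_i(x)$ lists the marked points $T^lx$ with $|l|\le 2i-W$ together with their complete words. It therefore determines $\chi(T^lx)$ for $|l|\le 2i-2W$, which is (ii).
\end{proof}

An \emph{entourage} is an open symmetric subset $E$ of $X\times X$ that contains the diagonal. Write $E[x]=\{y:\ (x,y)\in E\}$, and let $E^{\circ k}$ be the $k$-fold composition of the relation $E$. A set $B$ is \emph{$E$-small} if $B\times B\subseteq E$.

\begin{lemma}\label{lem:frink}
Let $\mu\ge2$ be an integer. Let $E_0=X\times X,E_1,E_2,\ldots$ be entourages whose intersection is the diagonal, such that $E_{k+1}^{\circ 2\mu}\subseteq E_k$ for all $k$. Then there is a metric $d$ that induces the topology of $X$ and satisfies
\begin{equation}\label{eq:frink}
\{d<\mu^{-k}\}\subseteq E_k\subseteq\{d\le \mu^{-k}\}\qquad\forall\, k\ge 0.
\end{equation}
\end{lemma}

\begin{proof}
Give a pair of distinct points the length $\mu^{-k}$, where $k$ is the largest index for which the pair lies in $E_k$. Let $d(x,y)$ be the infimum of the total lengths of the chains of such pairs that lead from $x$ to $y$. The second inclusion in~\eqref{eq:frink} is clear.

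For the first inclusion, fix $k_0$ and consider only chains whose links all have length at least $\mu^{-k_0}$. We show, by downward induction on $k$, that the endpoints of such a chain lie in $E_k$ if its total length is less than $\mu^{-k}$. If $k\ge k_0$, the chain is empty. If $k<k_0$, note that every link lies in $E_{k+1}$. Repeatedly remove from the chain its longest initial part of length less than $\mu^{-k-1}$, together with the next link if there is one. Each removal except the last one takes away length at least $\mu^{-k-1}$, so there are at most $\mu$ removals. By the inductive hypothesis, the endpoints of the chain lie in $E_{k+1}^{\circ2\mu}\subseteq E_k$.

By~\eqref{eq:frink}, $d$ is a metric and the identity map $X\to(X,d)$ is continuous. It is a homeomorphism because $X$ is compact.
\end{proof}

\section{The doubling metric}\label{sec:metric}

With $b$ as in~\eqref{eq:def b}, define
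\begin{equation}\label{eq:constants}
m\eqdef n+1,\qquad M\eqdef(64m)^nb^{4m},\qquad a\eqdef 6M^3,\qquad C\eqdef(16m^2)^n(a^2b)^{4m}.
\end{equation}
Fix an integer $\mu\ge 4m$ and write $\Lambda=2\mu$. It is important that the constants in~\eqref{eq:constants} do not depend on $\mu$.

For a pseudometric $\sigma$ on $X$ let
$$
\sigma^+(x,y)\eqdef\max_{|l|\le 1}\sigma(T^lx,T^ly).
$$
Call $\sigma$ \emph{tame} if it is continuous and every set of $\sigma$-diameter at most $8$ can be covered by $M$ sets of $\sigma^+$-diameter at most $1/4$. The following lemma is one stage of the construction.

\begin{lemma}\label{lem:stage}
Let $\sigma$ be tame and let $\{G,G'\}$ be an open cover of $X$. Then there exist a tame pseudometric $\sigma'$, an integer $k\ge1$, and entourages
$$
\{\sigma<1\}=E_0\supseteq E_1\supseteq\cdots\supseteq E_k=\{\sigma'<1\},
$$
such that $E_1\subseteq (G\times G)\cup(G'\times G')$, and such that for $0\le j<k$:
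\begin{enumerate}
\item[(a)] $E_{j+1}^{\circ 2\mu}\subseteq E_j$;
\item[(b)] if $(x,y)\in E_{j+1}$, then $(Tx,Ty)\in E_j$ and $(T^{-1}x,T^{-1}y)\in E_j$;
\item[(c)] for every $x\in X$, the set $E_j[x]$ can be covered by $C\mu^n$ sets that are $E_{j+1}$-small.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:metric} assuming Lemma~\ref{lem:stage}]
Let $\mu$ be the least integer with $\mu\ge 4m$ and $C\mu^n\le\mu^s$. The asserted bound on $\log \mu$ follows from~\eqref{eq:def b} and~\eqref{eq:constants}.

Choose a sequence of open covers $\{G_i,G_i'\}$ such that for all distinct $x,y\in X$ there is $i$ with $x\notin G_i$ and $y\notin G_i'$. For example, take the pairs of members of a countable base that have disjoint closures, and pass to the complements of these closures. The zero pseudometric is tame. Starting from it, apply Lemma~\ref{lem:stage} repeatedly, using the $i$th cover at the $i$th stage, and concatenate the resulting lists. We obtain entourages $E_0=X\times X,E_1,E_2,\ldots$ that satisfy (a), (b) and (c) for all $j\ge 0$, and whose intersection is the diagonal. Let $d$ be the metric given by Lemma~\ref{lem:frink}. Note that $d\le 1$.

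If $\mu^{-k-2}\le d(x,y)<\mu^{-k-1}$ for some $k\ge0$, then (b) and~\eqref{eq:frink} give
$$
d(T^{\pm1}x,T^{\pm1}y)\le\mu^{-k}\le\mu^2d(x,y).
$$
The bound $\mu^2d(x,y)$ is trivial when $d(x,y)\ge1/\mu$. So $T$ is $\mu^2$-bi-Lipschitz.

Let $B$ be a nonempty $r$-separated set of diameter at most $R$, where $R\ge r$. By~\eqref{eq:frink} there are $x\in B$ and $k\ge0$ with $B\subseteq E_k[x]$ and $\mu^{-k-1}\le R$. Let $j\ge 1$ be minimal with $\mu^{-k-j}<r$. Then $\mu^j\le\mu^2R/r$. Applying (c) $j$ times covers $B$ by at most $\mu^{sj}$ sets that are $E_{k+j}$-small, and each of them contains at most one point of $B$. Hence $|B|\le\mu^{2s}(R/r)^s$.
\end{proof}

The remainder of this section contains the proof of Lemma~\ref{lem:stage}. Fix $\sigma$, $G$ and $G'$ as in its statement.

\subsection{Recording the previous stage by colors}

\begin{lemma}\label{lem:colors}
There is an open cover $\mathscr U=\{U_1,\ldots,U_a\}$ that refines $\{G,G'\}$, such that whenever $x$ and $y$ lie in a common member of $\mathscr U$,
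\begin{equation}\label{eq:rigid}
\min_{|l|\le 1}\sigma(T^lx,T^ly)<2\implies\sigma(x,y)<1.
\end{equation}
\end{lemma}

\begin{proof}
In this proof distances are measured by $\sigma$. Let $\mathscr N$ be a maximal $\frac12$-separated set; it is finite because $\sigma$ is continuous. The open sets $V_z=\{x:\ \sigma(x,z)<\frac12\}$, where $z\in\mathscr N$, cover $X$. Say that $z,z'\in\mathscr N$ are in conflict if $\sigma(T^lx,T^ly)<2$ for some $x\in V_z$, $y\in V_{z'}$ and $|l|\le1$.

Fix $z$ and $l$; we count the possible $z'$. By tameness, $T^lV_z$ is covered by $M$ sets of diameter at most $1/4$. The point $T^ly$ lies in the $2$-neighborhood of one of them. These neighborhoods have diameter at most $8$, so by tameness again $y$ lies in one of $M^2$ fixed sets of diameter at most $1/4$. The point $z'$ lies in the $\frac12$-neighborhood of one of the latter sets. By a third use of tameness, each such neighborhood contains at most $M$ points of $\mathscr N$.

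Thus $z$ is in conflict with at most $3M^3$ points, including itself. We can therefore color $\mathscr N$ with $3M^3$ colors so that distinct points in conflict get different colors. For each color, take the union of the sets $V_z$ of that color. If $x$ and $y$ lie in such a union and satisfy the hypothesis of~\eqref{eq:rigid}, then they lie in the same $V_z$, so $\sigma(x,y)<1$. To finish, intersect each of these unions with $G$ and with $G'$.
\end{proof}

\subsection{Interpolating between the names}

Apply Lemma~\ref{lem:names} to the cover $\mathscr U$ of Lemma~\ref{lem:colors} and to each of the sets $Z_c$ of Lemma~\ref{lem:decomposition}. We get $W\in\N$ and filtrations $P^c,Q^c$ for $c\in\{0,\ldots,n\}$. Choose $k\in\N$, then $\e>0$, and then $J,H\in\N$, so that
\begin{equation}\label{eq:parameters}
8\Lambda^{-k}\le\mu^{-2W-5},\qquad \e=\frac{\Lambda^{-k}}{32m\mu},\qquad 2m\mu^{3-J}\le\e,\qquad \frac{2m}{2H+1}\le\e.
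\end{equation}

Let $\Omega_c$ be the open set of those points near which all the functions $P^c_i,Q^c_i$ with $i\le J$ are constant. The open set $\bigcap_{|l|\le H}T^l\Omega_c$ contains $Z_c$, because $Z_c$ is invariant. So these $m$ sets cover $X$. Let $\varphi_0,\ldots,\varphi_n$ be a continuous partition of unity subordinate to them, and define
$$
t_c\eqdef\frac{2m}{2H+1}\sum_{|l|\le H}\varphi_c\circ T^l\qquad\mathrm{and}\qquad u_c\eqdef\max\{t_c-1,0\}.
$$
Then $\sum_{c}t_c=2m$. Let $\mathscr F$ be the list of the $2m$ pairs $(u_c,P^c)$ and $(t_c,Q^c)$. If $(w,\pi)\in\mathscr F$, then $w$ vanishes outside the corresponding $\Omega_c$, and
\begin{equation}\label{eq:almost invariant}
0\le w\le 2m\qquad\mathrm{and}\qquad|w\circ T^{\pm1}-w|\le\e.
\end{equation}

For $(w,\pi)\in\mathscr F$ and $i\le J$ set
$$
\langle w,\pi_i\rangle(x,y)\eqdef
\begin{cases}
|w(x)-w(y)|&\text{if }\pi_i(x)=\pi_i(y),\\
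\max\{w(x),w(y)\}&\text{otherwise.}
\end{cases}
$$
This equals $\|w(x)e_{\pi_i(x)}-w(y)e_{\pi_i(y)}\|_\infty$, where the $e$'s are coordinate vectors indexed by the values of $\pi_i$. Since $\pi_i$ is locally constant on $\{w>0\}$, it is a continuous pseudometric. Hence so is
\begin{equation}\label{eq:def p}
p\eqdef\max_{(w,\pi)\in\mathscr F}\ \max_{0\le i\le J}\ \mu^{-i}\langle w,\pi_i\rangle.
\end{equation}
Note that $p\le 2m$.

\begin{lemma}\label{lem:p basic}
If $p(x,y)<1$, then $x$ and $y$ lie in a common member of $\mathscr U$. Also, $p^+\le\mu p+2\e$.
\end{lemma}

\begin{proof}
There is $c$ with $t_c(x)\ge2$, so that $u_c(x)\ge1$. If $p(x,y)<1$, this forces $P_0^c(x)=P_0^c(y)$, and part (i) of Lemma~\ref{lem:names} gives the first assertion.

Let $|l|\le 1$ and $i<J$. Considering separately the cases $\pi_{i+1}(x)=\pi_{i+1}(y)$ and $\pi_{i+1}(x)\ne\pi_{i+1}(y)$, we get from~\eqref{eq:almost invariant} that
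$$
\langle w,\pi_i\rangle(T^lx,T^ly)\le\langle w,\pi_{i+1}\rangle(x,y)+2\e.
$$
The terms of~\eqref{eq:def p} with $i=J$ are at most $\e$, by~\eqref{eq:parameters}. The second assertion follows.
\end{proof}

The second half of the next lemma is what stops the constants from growing.

\begin{lemma}\label{lem:covering}
Let $r\ge\Lambda^{-k}$ and let $q\le 8m\mu$ be a positive integer. Every set $B\subseteq X$ of $p$-diameter at most $r$ can be partitioned into at most $(2mq)^n(a^2b)^{4m}$ sets of $p^+$-diameter at most $r/q$. If in addition $r\le\mu^{-2W-5}$, then $(2mq)^nb^{4m}$ sets suffice.
\end{lemma}

\begin{proof}
Assume that $B\ne\emptyset$. For $(w,\pi)\in\mathscr F$, let $i(w)$ be the least integer $i\ge0$ with $\mu^{-i}\sup_Bw\le r$. By~\eqref{eq:parameters} we have $i(w)\le J-3$. We claim that
\begin{equation}\label{eq:constant}
i(w)\ge1\implies \pi_{i(w)-1}\text{ is constant on }B.
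\end{equation}
Indeed, there is $x\in B$ with $\mu^{-(i(w)-1)}w(x)>r$. Any point at which $\pi_{i(w)-1}$ differs from its value at $x$ is at $p$-distance more than $r$ from $x$. It follows that $\pi_{i(w)+3}$ takes at most $a^8$ values on $B$ if $\pi=P^c$, and at most $b^4$ values if $\pi=Q^c$. This is also true when $i(w)=0$.

Each $t_c$ oscillates by at most $r$ on $B$. For $c\in\{1,\ldots,n\}$, divide the range of $t_c$ on $B$ into $2mq$ intervals of length at most $r/(2mq)$. Partition $B$ according to these intervals and according to the values of $\pi_{i(w)+3}$ for all $(w,\pi)\in\mathscr F$. There are at most $(2mq)^n(a^2b)^{4m}$ parts. Since $\sum_ct_c$ is constant, all the functions $t_0,\ldots,t_n$ and $u_0,\ldots,u_n$ oscillate by at most $r/(2q)$ on each part.

Let $x,y$ lie in the same part, and let $(w,\pi)\in\mathscr F$ and $|l|\le1$. If $i\le i(w)+2$, then $\pi_i(T^lx)=\pi_i(T^ly)$, and so
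$$
\mu^{-i}\langle w,\pi_i\rangle(T^lx,T^ly)\stackrel{\eqref{eq:almost invariant}}{\le}\frac r{2q}+2\e\stackrel{\eqref{eq:parameters}}{\le}\frac rq.
$$
If $i\ge i(w)+3$, then, because $\mu^3\ge16m\mu\ge2q$,
$$
\mu^{-i}\langle w,\pi_i\rangle(T^lx,T^ly)\le\mu^{-i}\Big(\sup_Bw+\e\Big)\le\frac{2r}{\mu^3}\le\frac rq.
$$
This proves the first assertion.

Suppose now that $r\le\mu^{-2W-5}$. We show that for each $c$ there is no need to partition according to $P^c_{i(u_c)+3}$. If $u_c$ vanishes on $B$, then $u_c\le\e\le r/q$ on $T^lB$ for $|l|\le 1$, so all the terms that come from $(u_c,P^c)$ are at most $r/q$ in any case. Otherwise $\sup_Bt_c>1$, and therefore $i(t_c)\ge2W+5$. By~\eqref{eq:constant} and part (ii) of Lemma~\ref{lem:names}, the function $P^c_{2i(t_c)-2-2W}$ is constant on $B$. Since $u_c\le t_c$, we have
$$
2i(t_c)-2-2W\ge i(t_c)+3\ge i(u_c)+3.
$$
So $P^c_{i(u_c)+3}$ is already constant on $B$.
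\end{proof}

\subsection{Completing a stage}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Define
$$
\rho(x,y)\eqdef
\begin{cases}
\min\{p(x,y),1\}&\text{if }\sigma(x,y)<1,\\
1&\text{otherwise.}
\end{cases}
$$
If $\rho(x,y)+\rho(y,z)<1$, then $\sigma(x,z)<2$ and $p(x,z)\le\rho(x,y)+\rho(y,z)<1$. By Lemma~\ref{lem:p basic} and~\eqref{eq:rigid} we get $\sigma(x,z)<1$, and hence $\rho(x,z)=p(x,z)$. Thus $\rho$ is a pseudometric. It is continuous because it agrees with $p$ near the diagonal. Applying Lemma~\ref{lem:p basic} and~\eqref{eq:rigid} to each of the pairs $(T^lx,T^ly)$ with $|l|\le1$, we also see that
\begin{equation}\label{eq:rho is p}
\sigma(x,y)<2\ \text{ and }\ p^+(x,y)<1\implies\rho^+(x,y)=p^+(x,y).
\end{equation}

Set $\sigma'=\Lambda^k\rho$ and $E_0=\{\sigma<1\}$, and set $E_j=\{\rho<\Lambda^{-j}\}$ for $1\le j\le k$. Since $\{\rho<1\}\subseteq E_0$, property (a) is the triangle inequality for $\rho$. The inclusion $E_1\subseteq(G\times G)\cup(G'\times G')$ follows from Lemma~\ref{lem:p basic}, because $\mathscr U$ refines $\{G,G'\}$.

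If $(x,y)\in E_{j+1}$, then $\sigma(x,y)<1$ and $p(x,y)<\Lambda^{-j-1}$. By Lemma~\ref{lem:p basic},
$$
p^+(x,y)<\tfrac12\Lambda^{-j}+2\e<\Lambda^{-j}.
$$
So $\rho^+(x,y)<\Lambda^{-j}$ by~\eqref{eq:rho is p}, which gives (b).

For $0\le j<k$, any two points of $E_j[x]$ are at $\sigma$-distance less than $2$, and the $p$-diameter of $E_j[x]$ is at most $r=2m\Lambda^{-j}$. Lemma~\ref{lem:covering}, with $q=8m\mu$, partitions $E_j[x]$ into at most $C\mu^n$ sets of $p^+$-diameter at most $\frac12\Lambda^{-j-1}$. By~\eqref{eq:rho is p} these sets are $E_{j+1}$-small. This is (c).

It remains to check that $\sigma'$ is tame. A set of $\sigma'$-di\-am\-e\-ter at most $8$ has $\rho$-diameter at most $r=8\Lambda^{-k}<1$. It is therefore $E_0$-small, and its $p$-diameter is at most $r$. By~\eqref{eq:parameters}, the second assertion of Lemma~\ref{lem:covering} applies with $q=32$. It partitions the set into at most $(64m)^nb^{4m}=M$ parts of $p^+$-diameter at most $\frac14\Lambda^{-k}$. By~\eqref{eq:rho is p}, these parts have $(\sigma')^+$-diameter at most $1/4$.
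\end{proof}

\section{The random embedding}\label{sec:random}

Here we prove Proposition~\ref{prop:assouad}. Rescale so that $\diam(X)<1$. We work with the supremum norm $\|\cdot\|$ on $\R^N$, which affects the distortion by a factor of at most $\sqrt N$. Since $N>2s$, we can fix $\alpha\in(0,1)$ such that
\begin{equation}\label{eq:alpha}
\alpha N>2s+\eta,\qquad\text{where}\quad\eta\eqdef2(1-\alpha)s.
\end{equation}
Let $\tau=2^{-\ell}$, where $\ell\in\N$ will be chosen later. We assume from the start that
\begin{equation}\label{eq:tau}
\ell\tau^{1-\alpha}\le\tfrac12\qquad\mathrm{and}\qquad\tau^\alpha\le\tfrac15.
\end{equation}
In this section, $\lesssim$ hides a factor of the form $(2K)^\kappa$, where $\kappa$ depends only on $N$ and $s$. In particular, this factor does not depend on $\ell$.

For $j\ge0$ let $\mathscr N_j$ be a maximal $2^{-j}$-separated subset of $X$. Given vectors $v_{j,z}\in[-1,1]^N$ for $z\in\mathscr N_j$, define
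$$
g_j(x)\eqdef\sum_{z\in\mathscr N_j}\max\{2-2^jd(x,z),0\}\,v_{j,z}.
$$
At most $K4^s$ of the terms are nonzero at any point. Hence $\|g_j\|\lesssim1$, and the Lipschitz constant of $g_j$ is $\lesssim2^j$. For $k\ge0$ let
$$
f_k\eqdef\tau^{(\alpha-1)k}\sum_{j=k\ell}^{(k+1)\ell-1}2^{-j}g_j,\qquad F_k\eqdef\sum_{i=0}^{k-1}f_i,\qquad F_\infty\eqdef\sum_{i=0}^\infty f_i.
$$
Then $\|f_k\|\lesssim\tau^{\alpha k}$, and the Lipschitz constant of $f_k$ is $\lesssim\ell\tau^{(\alpha-1)k}$. Summing geometric series and using~\eqref{eq:tau}, we find $1\le A\lesssim1$ such that for every choice of the vectors $v_{j,z}$,
\begin{equation}\label{eq:stability}
d(x,y)\le\tau^k\ \text{ and }\ k\le i\le\infty\implies\|F_i(x)-F_k(y)\|\le2A\tau^{\alpha k}.
\end{equation}
In particular, $\|F_\infty(x)-F_\infty(y)\|\le4A\tau^{\alpha k}$ whenever $d(x,y)\le\tau^k$. Therefore
\begin{equation}\label{eq:upper}
\|F_\infty(x)-F_\infty(y)\|\le4A\tau^{-\alpha}d(x,y)^\alpha\qquad\forall\, x,y\in X.
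\end{equation}

\subsection{The lower bound}

Write $Y_k=\mathscr N_{k\ell}$. Say that two points $x,y\in Y_k$, possibly equal, \emph{$k$-collide} if
$$
\|F_k(x)-F_k(y)\|\le5A\tau^{\alpha k}.
$$
Call $F_k$ \emph{good} if every $x\in Y_k$ $k$-collides with at most $\tau^{-\eta}$ points of $Y_k$, all of which are at distance less than $3\tau^{k-1}$ from $x$. Since $Y_0$ is a single point, $F_0$ is good.

\begin{lemma}\label{lem:good suffices}
If $F_k$ is good for every $k$, then for all $x,y\in X$,
$$
\|F_\infty(x)-F_\infty(y)\|\ge\frac{A\tau^2}5d(x,y)^\alpha.
$$
\end{lemma}

\begin{proof}
For $x\ne y$ choose $k\ge1$ with $5\tau^k\le d(x,y)<5\tau^{k-1}$. Choose $x',y'\in Y_{k+1}$ within distance $\tau^{k+1}$ of $x$ and $y$, respectively. Then $d(x',y')\ge3\tau^k$, so $x'$ and $y'$ do not $(k+1)$-collide. By~\eqref{eq:stability}, $\|F_\infty(x)-F_\infty(y)\|\ge A\tau^{\alpha(k+1)}$, which implies the stated bound.
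\end{proof}

Now fix $k\ge 0$ and fix the maps $f_0,\ldots,f_{k-1}$. Let the vectors $v_{j,z}$ with $k\ell\le j<(k+1)\ell$ be independent and uniformly distributed on $[-1,1]^N$. For $\delta\ge 0$ put
$$
\omega(\delta)\eqdef\min\left\{1,\left(\frac{30A\tau^{k+\alpha}}\delta\right)^N\right\},
$$
with the convention $\omega(0)=1$.

\begin{lemma}\label{lem:collision}
Let $x_0,\ldots,x_\nu\in Y_{k+1}$, and write $\delta_i=\min\{3\tau^k,d(x_i,\{x_0,\ldots,x_{i-1}\})\}$. The probability that all of $x_1,\ldots,x_\nu$ $(k+1)$-collide with $x_0$ is at most $\prod_{i=1}^\nu\omega(\delta_i)$.
\end{lemma}

\begin{proof}
We use induction on $\nu$. If $\delta_\nu<6\tau^{k+1}$, then $\omega(\delta_\nu)=1$ and the inductive step is trivial. Otherwise let $j$ be the least integer with $3\cdot2^{-j}\le\delta_\nu$. Then $k\ell\le j<(k+1)\ell$ and $2^j\le6/\delta_\nu$. Choose $z\in\mathscr N_j$ with $d(z,x_\nu)<2^{-j}$. For $i<\nu$ we have $d(z,x_i)>2^{1-j}$, so the values of $F_{k+1}$ at $x_0,\ldots,x_{\nu-1}$ do not depend on $v_{j,z}$.

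Condition on all the vectors other than $v_{j,z}$. Then $F_{k+1}(x_\nu)$ is uniformly distributed on a cube of side at least $2\tau^{(\alpha-1)k}2^{-j}$. The conditional probability that $x_\nu$ $(k+1)$-collides with $x_0$ is therefore at most $(5A\tau^{k+\alpha}2^j)^N\le\omega(\delta_\nu)$.
\end{proof}

\begin{lemma}\label{lem:multiplicity}
For $x\in Y_{k+1}$, let $\Gamma_x$ be the number of points $y\in Y_{k+1}$ with $d(x,y)<3\tau^k$ that $(k+1)$-collide with $x$. Then $\Pr[\Gamma_x>\tau^{-\eta}]\lesssim\tau^N$.
\end{lemma}

\begin{proof}
Decompose $Y_{k+1}$ into dyadic annuli around a point $w\in X$. Since $N>s$, homogeneity gives
$$
\Theta\eqdef\sup_{w\in X}\sum_{y\in Y_{k+1}}\omega(d(y,w))\lesssim\sum_{i=0}^\infty2^{-iN}\left(\frac{2^i\cdot30A\tau^{k+\alpha}}{\tau^{k+1}}\right)^s\lesssim\tau^{-\eta/2}.
$$
Let $\nu=\lceil2N/\eta\rceil$. Expand $\Gamma_x^\nu$ as a sum over $\nu$-tuples $x_1,\ldots,x_\nu$, and apply Lemma~\ref{lem:collision} with $x_0=x$. In each term $d(x_i,x_0)<3\tau^k$, so $\omega(\delta_i)\le\sum_{i'<i}\omega(d(x_i,x_{i'}))$. Summing over $x_\nu,\ldots,x_1$, in this order, yields $\mathbb E[\Gamma_x^\nu]\le\nu!\,\Theta^\nu$. By Markov's inequality, $\Pr[\Gamma_x>\tau^{-\eta}]\lesssim\tau^{\nu\eta/2}\le\tau^N$.
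\end{proof}

We use the symmetric Lov\'asz Local Lemma~\cite{EL75}, in the following form (see~\cite[Ch.~5]{AS08}). Suppose that each of finitely many events has probability at most $\theta$ and is determined by a subset of a family of independent random variables. Suppose also that each of these subsets meets at most $D$ of the others. If $e\theta(D+1)\le1$, then with positive probability none of the events occurs.

\begin{lemma}\label{lem:induction}
One can choose $\ell$, independently of $k$ and with $1/\tau\lesssim1$, so that if $F_k$ is good then $F_{k+1}$ is good with positive probability.
\end{lemma}

\begin{proof}
Assign to each $x\in Y_{k+1}$ a parent $\bar x\in Y_k$ with $d(x,\bar x)\le\tau^k$. If $x$ and $y$ $(k+1)$-collide, then by~\eqref{eq:stability} and~\eqref{eq:tau},
$$
\|F_k(\bar x)-F_k(\bar y)\|\le4A\tau^{\alpha k}+5A\tau^{\alpha(k+1)}\le5A\tau^{\alpha k},
$$
so their parents $k$-collide. Consequently, $F_{k+1}$ is good unless one of the following events occurs.
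\begin{itemize}
\item For a pair $x,y\in Y_{k+1}$ with $d(x,y)\ge3\tau^k$ whose parents $k$-collide: the event that $x$ and $y$ $(k+1)$-collide.
\item For a point $x\in Y_{k+1}$: the event that $\Gamma_x>\tau^{-\eta}$.
\end{itemize}
By Lemmas~\ref{lem:collision} and~\ref{lem:multiplicity}, each of these events has probability $\lesssim\tau^{\alpha N}$.

Call the one or two points that index an event its sites. A point of $Y_k$ has $\lesssim\tau^{-s}$ children, and $F_k$ is good. Hence each point of $Y_{k+1}$ is a site of $\lesssim\tau^{-s-\eta}$ events. An event is determined by those random vectors $v_{j,z}$ for which $z$ is within distance $5\tau^k$ of one of its sites, and a ball of radius $10\tau^k$ contains $\lesssim\tau^{-s}$ points of $Y_{k+1}$. So each event shares a variable with $\lesssim\tau^{-2s-\eta}$ others. In the notation above,
$$
e\theta(D+1)\lesssim\tau^{\alpha N-2s-\eta}.
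$$
The exponent is positive by~\eqref{eq:alpha}. It therefore suffices to take $\ell=\lceil\kappa\log(2K)\rceil$ with $\kappa=\kappa(N,s)$ large enough, and this also ensures~\eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:assouad}]
Using Lemma~\ref{lem:induction}, choose $f_0,f_1,\ldots$ one after the other so that every $F_k$ is good. By~\eqref{eq:upper} and Lemma~\ref{lem:good suffices}, $F_\infty$ embeds $(X,d^\alpha)$ with distortion at most $20\tau^{-3}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ and $\mu$ be given by Theorem~\ref{thm:metric} with $s=n+\frac14$. Apply Proposition~\ref{prop:assouad} with $N=2n+1$ and $K=\mu^{2s}$, and let $f$ be the resulting embedding. The conclusion holds with $L=\mu^2(2\mu^{2s})^\kappa$, and this $L$ satisfies~\eqref{eq:L bound}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
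Clearly (iii) implies (ii), and (ii) implies (i) by Theorem~\ref{thm:kush}. Assume (i), and let $f$ be as in Theorem~\ref{thm:main}. Extend $f\circ T\circ f^{-1}$ and its inverse, one coordinate at a time, to Lipschitz maps $\Phi,\Psi:\R^{2n+1}\to\R^{2n+1}$. Then $\Phi$ realizes $T$, which is (ii). For (iii) we use Klee's trick~\cite{Kle55}. The map
$$
(u,v)\mapsto\big(v+\Phi(u),\ u-\Psi(v+\Phi(u))\big)
$$
of $\R^{2n+1}\times\R^{2n+1}$ is the composition of two Lipschitz shears and the exchange of the two factors. It is therefore bi-Lipschitz and volume preserving, and it sends $(f(x),0)$ to $(f(Tx),0)$.
\end{proof}

\section{Noninvertible maps and smooth maps}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(a)]
Let $\mathscr C$ be the Cantor set and let $X_0,X_1,\ldots$ be disjoint copies of $\mathscr C\times[0,1]$. Let $X$ be the one-point compactification of their disjoint union, so that $\dim X=1$. Choose continuous surjections $\psi_k:\mathscr C\to X_k$. Define $T(c,t)=\psi_k(c)$ for $(c,t)\in X_{k+1}$, and let $T$ send $X_0\cup\{\infty\}$ to $\infty$. Then $T$ is continuous, and its only invariant probability measure is the point mass at $\infty$. By the variational principle, $h(T)=0$.

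Suppose that $X$ is embedded in $\R^N$ so that $T$ is $L$-Lipschitz. Let $\nu_k(r)$ be the largest size of an $r$-separated subset of $X_k$. By compactness there is $\delta_k>0$ such that the two endpoints of each arc $\{c\}\times[0,1]\subseteq X_{k+1}$ are at distance at least $\delta_k$. Each such arc contains an $(r/L)$-separated set with at least $\delta_kL/r$ points. Every point of $X_k$ is the image of such an arc, and two arcs whose images are at distance at least $r$ are themselves at distance at least $r/L$. Hence
$$
\nu_{k+1}(r/L)\ge\frac{\delta_kL}r\,\nu_k(r).
$$
By induction, $\inf_{r>0}r^k\nu_k(r)>0$ for every $k$. For $k>N$ this is impossible in a bounded subset of $\R^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(b)]
Let $X_0,X_1,\ldots$ be disjoint copies of $\{0,1\}^\Z$, and let $X$ be the one-point compactification of their disjoint union. Let $T$ fix $\infty$ and act on each $X_k$ as the shift. Then $\dim X=0$, and $h(T)=1$ by the variational principle.

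Suppose that $X\subseteq\R^N$ and that $T$ is the restriction of a $C^1$ map $\Phi$. Let $S$ be the derivative of $\Phi$ at the fixed point $\infty$. Write $\R^N=V_1\oplus V_2$, where the $S$-invariant subspaces $V_1$ and $V_2$ correspond to the eigenvalues of modulus at most $1$ and greater than $1$, respectively. For every $\lambda>1$ that is close enough to $1$, there are norms with $\|Sv\|\le\lambda\|v\|$ on $V_1$ and $\|Sv\|\ge\lambda^2\|v\|$ on $V_2$. Equip $\R^N$ with the norm $\|v\|=\max\{\|v_1\|,\|v_2\|\}$, and set $\delta=(\lambda^2-\lambda)/2$. For large $k$, the set $X_k$ lies in a ball on which $\Phi-S$ is $\delta$-Lipschitz.

Let $x,y\in X_k$ be distinct, and write $v=x-y$ and $v'=Tx-Ty$. If $\|v_2\|\ge\|v_1\|$, then
$$
\|v'_2\|\ge(\lambda^2-\delta)\|v\|=(\lambda+\delta)\|v\|\ge\|v_1'\|.
$$
Iterating this would give $\|T^ix-T^iy\|\to\infty$, which is absurd. So $\|v\|=\|v_1\|$ for all pairs in $X_k$, and therefore $\|v'\|=\|v_1'\|\le\lambda^2\|v\|$. Theorem~\ref{thm:kush}, applied to $X_k$, now gives $1\le2N\log\lambda$. This is false when $\lambda$ is close to $1$.
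\end{proof}

\end{document}
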